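\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,dsfont,enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathds{1}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fr}{\mathfrak{r}}
\allowdisplaybreaks

\title[The quantum anomaly of 2D Bose gases]{Derivation of the quantum anomaly for the breathing mode of two-dimensional Bose gases}
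\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two-dimensional Bose gases after a sudden change of the frequency of a harmonic trap. Non-linear Schr\"odinger theory is scale invariant and predicts that the cloud oscillates at exactly twice the trap frequency. We prove that the many-body dynamics breaks this symmetry and compute the frequency shift at every fixed amplitude, which confirms the quantum anomaly predicted by Olshanii, Perrin and Lorent. For repulsive interactions the result is uniform in the particle number, from the Gross--Pitaevskii regime to the thermodynamic limit. It also holds for attractive gases in the almost Gross--Pitaevskii regime. In a part of the Thomas--Fermi regime we follow the gas for a number of periods of order $|\log\rho a^2|$, and show that on this time scale the Gross--Pitaevskii equation is wrong at leading order.
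\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider $N$ bosons in the plane, confined by a harmonic trap of frequency $\nu>0$. In units where $\hbar=2m=1$, their Hamiltonian is
\begin{equation}\label{eq:H}
H_\nu=\sum_{i=1}^N\Big(-\Delta_{x_i}+\frac{\nu^2}{4}|x_i|^2\Big)+\sum_{1\le i<j\le N}v(x_i-x_j),
\end{equation}
acting on the symmetric functions in $L^2(\R^{2N})$. Let $a^*$ be the largest constant such that $\|\nabla u\|_2^2\|u\|_2^2\ge \frac{a^*}{2}\|u\|_4^4$ on $H^1(\R^2)$. We allow two kinds of interactions.

\begin{assumption}\label{ass}
The function $w\in C_{\mathrm c}^\infty(\R^2)$ is fixed, real, radial and supported in the unit disc. The potential $v$ and its range $R=R_N$ satisfy one of the following conditions as $N\to\infty$.
\begin{enumerate}[leftmargin=11mm]
\item[(R)] \emph{Dilute repulsive gas.} We have $v=R^{-2}w(\cdot/R)$ with $w\ge0$ and $w(0)>0$. Moreover $\sqrt NR^2\to0$, and
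\[
g\coloneqq |\log(\sqrt NR^2)|^{-1}\quad\text{satisfies}\quad \liminf_{N\to\infty} Ng>0 .
\]
We put $\alpha=8\pi Ng$.
\item[(A)] \emph{Possibly attractive gas.} We have $v=(N-1)^{-1}R^{-2}w(\cdot/R)$, and the negative part of $w$ satisfies $\int w_-<a^*$. Either $R=e^{-N^\kappa}$ with $0<\kappa<1$, or $R=N^{-\beta}$ with $\beta$ large enough, depending on $w$. We put $g=1/N$ and $\alpha=\int w$.
\end{enumerate}
\end{assumption}

In case (R) the scattering length $a$ is a fixed multiple of $R$, and $g$ is asymptotic to $|\log\rho a^2|^{-1}$, where $\rho$ is the mean density. Bounded $Ng$ is the \emph{Gross--Pitaevskii regime}, and $Ng\to\infty$ is the \emph{Thomas--Fermi regime}.

To leading order, the gas is described by non-linear Schr\"odinger (NLS) theory. The ground state energy per particle is asymptotic to $\nu e(\alpha)$, where
\begin{equation}\label{eq:nls}
e(\alpha)=\inf_{\|u\|_2=1}\int_{\R^2}\Big(|\nabla u|^2+\frac{|x|^2}{4}|u|^2+\frac\alpha2|u|^4\Big),
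\end{equation}
and the motion in a trap of frequency $\omega$ is modelled by the Gross--Pitaevskii equation
\begin{equation}\label{eq:gp}
\ii\partial_tu=\Big(-\Delta+\frac{\omega^2}{4}|x|^2+\alpha|u|^2\Big)u .
\end{equation}
In two dimensions the kinetic and interaction terms scale in the same way. This is why stability depends on the single number $a^*$. Pitaevskii and Rosch \cite{PR} found a dynamical consequence: for every solution of \eqref{eq:gp}, the quantity $\int|x|^2|u|^2$ is a constant plus a sinusoid of frequency exactly $2\omega$. This oscillation is called the \emph{breathing mode}.

The Hamiltonian \eqref{eq:H} has no such symmetry, since the effective coupling depends logarithmically on the density. Olshanii, Perrin and Lorent \cite{OPL} inserted this dependence into the hydrodynamic equations and predicted that, in the Thomas--Fermi regime, small oscillations have frequency
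\begin{equation}\label{eq:opl}
\Omega\approx2\omega\Big(1+\frac{1}{4|\log\rho a^2|}\Big).
\end{equation}
They also found numerically that the shift depends on the amplitude. The effect is called a \emph{quantum anomaly}, because a symmetry of the classical field theory is lost upon quantisation. Its fermionic analogue \cite{Hof} has been observed in experiments \cite{Hol,Pep}.

On the mathematical side, the leading order of the energy in case (R) is due to Lieb, Seiringer and Yngvason \cite{LY,LSY}. The next order is known for the homogeneous gas \cite{FGJMO}, and the Bogoliubov spectrum is known in the Gross--Pitaevskii regime on the torus \cite{CCS}. For attractive interactions, Junge and Visconti \cite{JV} extended the results of \cite{LNR,NR} and derived \eqref{eq:nls} for all $\beta>0$ and all $\kappa<1$. Frank and Seiringer \cite{FS} recently proved a static consequence of the broken scale invariance, namely the exponential growth of the binding energy of point-interacting bosons. Equation \eqref{eq:gp} was derived in \cite{JLP} for repulsive gases up to the Gross--Pitaevskii regime. Reichmann \cite{Rei} derived it, together with a norm approximation, for attractive gases with any $\beta$ and with $\kappa<1/4$. These results on spectra and dynamics concern bounded $Ng$, where the anomaly is of order $1/N$ and lies below their precision.

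The purpose of this paper is to derive the anomaly from the many-body Schr\"odinger equation. We obtain the shift of the breathing frequency at every fixed amplitude and for both kinds of interactions, with no upper bound on $N$ in terms of the diluteness. To our knowledge this is the first proof of the prediction of \cite{OPL}.

\section{Main results}

\subsection{Notations}

We write $X=(x_1,\dots,x_N)$ and $\langle A\rangle_\Phi=\langle\Phi,A\Phi\rangle$, and we denote by $B_r$ the disc of radius $r$ centred at the origin. The operator $H_0$ is \eqref{eq:H} without the trap. The ground state $\Psi^\nu$ of $H_\nu$ is unique, positive and of Schwartz class. Its energy $E(\nu)$ is also the bottom of the spectrum of $H_\nu$ on functions without any symmetry. Constants $C$ do not depend on $N$, and $o(\cdot)$ refers to the limit in Assumption~\ref{ass}.

We prepare the gas in the ground state of the trap of frequency $1$, and switch the frequency to a fixed value $\omega\in(0,\infty)\setminus\{1\}$. The state and the relative moment of inertia are then
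\[
\Psi_t=e^{-\ii tH_\omega}\Psi^1\qquad\text{and}\qquad q(t)=\frac{\langle|X|^2\rangle_{\Psi_t}}{\langle|X|^2\rangle_{\Psi_0}} .
\]
NLS theory predicts $q_0(t)=\cos^2(\omega t)+\omega^{-2}\sin^2(\omega t)$.

\subsection{Statement of the main results}

The function $e$ is positive and concave on $(-a^*,\infty)$. It is differentiable at every $\alpha\ge0$, where the minimiser is unique up to a phase, and at all but countably many $\alpha<0$. At such points we define
\begin{equation}\label{eq:gamma}
\gamma=\frac{\alpha^2e'(\alpha)}{4\pi Ne(\alpha)} .
\end{equation}
Unless $\alpha=0$, this number is positive and of order $g$. In the Thomas--Fermi regime $e(\alpha)$ is asymptotic to a multiple of $\sqrt\alpha$, so that $\gamma=(1+o(1))g$.

\begin{theorem}[Anomalous frequency shift]\label{th:shift}
Let $v$ satisfy Assumption~\ref{ass}. In case \textup{(A)}, suppose that $e$ is differentiable at $\alpha$. Let $q_*$ solve
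\begin{equation}\label{eq:ode}
\ddot q_*+4\omega^2q_*=2(1+\omega^2)+2\gamma\Big(\frac1{q_*}-1\Big),\qquad q_*(0)=1,\quad\dot q_*(0)=0 .
\end{equation}
Then, for every $T>0$,
\[
\boxed{\|q-q_*\|_{C^1([0,T])}=o(g).}
\]
Moreover, for every fixed integer $k\ge1$ and $N$ large, $\dot q$ vanishes somewhere in the interval $|2\omega t-k\pi|\le\pi/2$, and all its zeros there are of the form $k\pi/\Omega+o(g)$, where
\begin{equation}\label{eq:Omega}
\boxed{\Omega=2\omega\Big(1+\gamma\,\frac{\omega}{(1+\omega)^2}\Big).}
\end{equation}
\end{theorem}

The second theorem covers times so long that the shift becomes a leading order effect.

\begin{theorem}[Long times]\label{th:long}
Assume \textup{(R)}, $Ng\to\infty$ and $N\le\exp(10^{-3}/g)$. Then, for every $T>0$,
\[
\boxed{\sup_{0\le t\le T/g}\Big|q(t)-\cos^2\frac{\Omega t}{2}-\frac1{\omega^2}\sin^2\frac{\Omega t}{2}\Big|\longrightarrow0 .}
\]
Furthermore, for every bounded continuous $\varphi$ and uniformly in $0\le t\le T/g$,
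\begin{equation}\label{eq:profile}
\Big\langle\varphi\Big(\frac{x_1}{(Ng)^{1/4}\sqrt{q(t)}}\Big)\Big\rangle_{\Psi_t}\longrightarrow\frac1{32\pi}\int_{\R^2}\varphi(y)\,(8-|y|^2)_+\dd y .
\end{equation}
\end{theorem}

\noindent\textit{Remarks.}
\begin{enumerate}
\item In the Thomas--Fermi regime, \eqref{eq:Omega} reduces to \eqref{eq:opl} as $\omega\to1$, that is, for small amplitudes. For general $\omega$, equation \eqref{eq:ode} agrees to first order in $g$ with the modified scaling equation proposed in \cite{OPL}.
\item In case (R), Theorem~\ref{th:shift} holds however slowly $\sqrt NR^2$ tends to zero. It therefore covers the thermodynamic limit, in which $N\to\infty$ at fixed $\rho a^2$ before $\rho a^2\to0$. Bose--Einstein condensation is not used.
\item The frequency is shifted upwards for attractive as well as for repulsive interactions.
\item In the setting of Theorem~\ref{th:long}, no solution of \eqref{eq:gp} reproduces the size of the cloud up to times of order $1/g$, whatever coupling constant is chosen.
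\item We do not obtain the long-time statement for bounded $Ng$, or for $N$ arbitrarily large in terms of $g$. In those regimes we only prove Theorem~\ref{th:shift}. Hard discs are not covered.
\end{enumerate}

\subsection{Strategy of the proof}

We first change units. Put $\varepsilon=\sqrt{g/N}$ in case (R) and $\varepsilon=1$ in case (A). From now on we measure lengths in units of $\varepsilon^{1/2}$ and energies in units of $\varepsilon^{-1}$, and we keep the names $H_\nu$, $E(\nu)$, $v$, $R$ and $a$. Time is not rescaled. Thus
\[
H_\nu=H_0+\frac{\nu^2}4\cI,\qquad \cI=\varepsilon^2|X|^2,\qquad \Psi_t=e^{-\ii tH_\omega/\varepsilon}\Psi^1 .
\]
In case (R) the density is now of order one, the cloud has radius of order $\sqrt N$, and $R^2=g^{-1/2}e^{-1/g}$. In both cases $\Lambda\coloneqq1+|\log R|\le C/g$, and in case (A) we have $\Lambda/N\to0$.

The only many-body result that we take from the literature is the leading order of the energy,
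\begin{equation}\label{eq:input}
E(\nu)=(1+o(1))\,\varepsilon N\nu e(\alpha).
\end{equation}
In case (R) this is \cite[Theorems 1.1 and 1.3, and Section 3]{LSY}. Only the upper bound is needed, as we recover the lower bound in the proof of Lemma~\ref{lem:static}. In case (A) it is \cite[Theorem 2]{JV}, which applies to every even $w\in L^1\cap L^2$ with $\int w_-<a^*$. By monotonicity, \eqref{eq:input} is locally uniform in $\nu$. We write $\sE=E(1)$. This is of order $gN$ in case (R) and of order $N$ in case (A). For $N$ large and locally uniformly in $\nu$, we also have
\begin{equation}\label{eq:coercive}
H_\nu\ge c_0\big(-\Delta_X+\nu^2\cI/4\big)
\end{equation}
with $c_0=c_0(w)\in(0,1]$. In case (R) we take $c_0=1$, and in case (A) we apply \eqref{eq:input} to $w/(1-c_0)$.

We call a normalised symmetric $\Phi$ \emph{admissible} for $\nu$ if $C^{-1}\le\nu\le C$ and $\langle H_\nu\rangle_\Phi\le C\sE$. Its \emph{excess energy} is $\cD=\langle H_\nu\rangle_\Phi-E(\nu)\ge0$. All the estimates below are uniform over admissible states, for any fixed value of this constant $C$.

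The starting point is the virial identity for $I(t)=\langle\cI\rangle_{\Psi_t}$,
\begin{equation}\label{eq:virial}
\ddot I=8\langle H_0\rangle_{\Psi_t}-2\omega^2I+4\cK[\Psi_t],
\end{equation}
where
\[
\cK[\Phi]=\sum_{i<j}\langle W(x_i-x_j)\rangle_\Phi\qquad\text{and}\qquad W=-2v-x\cdot\nabla v .
\]
The term $\cK$ measures the lack of scale invariance. It is a version of Tan's contact \cite{Tan}, whose relation to the anomaly was pointed out in \cite{Hof}. It is of order $g\sE$, and we have to compute it along the evolution with an error $o(g\sE)$. To do so, we compare $\Psi_t$ with the exact ground state that has the same moment of inertia, in the spirit of the modulated energy method \cite{Bre}. The argument closes if the error in $\cK$ is \emph{linear} in the excess energy. For pairs of particles that are far from all the others, we obtain such a bound by averaging in time. The remaining pairs belong to clusters of three or more particles, whose energy we bound by the excess energy itself.

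Let $h=-2\Delta+v$ on $L^2(\R^2)$, and let $f$ be the radial solution of $hf=0$ with $f(0)=1$. Put $m=(4\pi)^{-1}\int vf$, so that $rf'(r)=m$ for $r\ge R$. An integration by parts gives
\begin{equation}\label{eq:Wf}
\int Wf^2=\int v\,x\cdot\nabla f^2=8\pi\int_0^\infty(rf')'\,rf'\dd r=4\pi m^2 .
\end{equation}
In case (R), $m>0$ is a constant, $1\le f\le C$ on $B_R$, and $f(x)=m\log(|x|/a)$ outside $B_R$. The variational principle for the scattering length \cite{LY}, applied to the angular average $\overline\psi$ of a function $\psi$, reads
\begin{equation}\label{eq:scat}
\int_{B_r}\big(2|\nabla\psi|^2+v|\psi|^2\big)\ge\frac{4\pi}{\log(r/a)}|\overline\psi(r)|^2,\qquad r\ge R .
\end{equation}
In case (A), the integral equation for $f$ and $\Lambda/N\to0$ give $f=1+o(1)$ on $B_1$. Hence $m=(\alpha+o(1))/(4\pi N)$.

Given $i<j$, we use the variables $x=x_i-x_j$ and $Y=(y_{ij},(x_k)_{k\ne i,j})$, where $y_{ij}=(x_i+x_j)/2$, and we write $\Phi_{ij}(x,Y)$ for $\Phi(X)$. Fix a smooth $\eta:\R\to[0,1]$ that equals $1$ on $(-\infty,1/2]$ and $0$ on $[1,\infty)$, and let $\zeta(x)=\exp(4-\sqrt{1+|x|^2})$. For $R^{1/40}\le s\le1/2$ we define
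\[
n^s_{ij}(Y)=\sum_{k\ne i,j}\zeta\Big(\frac{x_k-y_{ij}}s\Big)\qquad\text{and}\qquad\chi^s_{ij}(Y)=\eta\big(n_{ij}^s(Y)\big)^2 .
\]
We call the pair \emph{$s$-isolated} if $|x_i-x_j|\le s$ and $n_{ij}^s\le1$. All the other particles are then farther than $3s$ from $y_{ij}$. In particular, distinct $s$-isolated pairs are disjoint and their centres are at least $2s$ apart. With $r=s^{40}$, we finally set
\begin{gather*}
p^s_{ij}(Y)=|\overline{\Phi}_{ij}(r,Y)|^2,\qquad \cP_s[\Phi]=\sum_{i<j}\int\chi_{ij}^s\,p_{ij}^s\dd Y,\\
\cB_s[\Phi]=R^{-2}\sum_{i<j}\big\langle(1-\chi_{ij}^s)\one_{\{|x_i-x_j|\le R\}}\big\rangle_\Phi ,
\end{gather*}
where the bar denotes the angular average in $x$. Thus $\cP_s$ is the density of isolated pairs at distance $r$, and $C\cB_s$ bounds the contribution of the other pairs to $\cK$.

\begin{proposition}[Isolated pairs]\label{prop:pairs}
Let $\Phi=\Phi(t)$ be a Schwartz class solution of $\ii\varepsilon\partial_t\Phi=H_\nu\Phi$ that is admissible for $\nu$. Let $U$ be supported in $B_R$, with $\|U\|_1\le C$. Then, for every time interval $J$ of length one,
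\[
\int_J\sum_{i<j}\int\chi_{ij}^s\,\Big|\int U(x)|\Phi_{ij}(x,Y)|^2\dd x-\frac{\int Uf^2}{f(r)^2}\,p_{ij}^s(Y)\Big|\dd Y\dd t\le Cg^{-4}sN .
\]
\end{proposition}

\begin{lemma}\label{lem:moment}
Let $\delta=\sqrt{c_0}/2$. If $\Phi=\Psi_t$ for some $t$, or if $\Phi=\Psi^\nu$ with $C^{-1}\le\nu\le C$, then
\[
\cB_s[\Phi]\le Cg^{-1}N^5s^{2\delta}.
\]
\end{lemma}

In case (R) we mostly work at scales that are powers of
\[
\sigma=\exp(-g^{-3/4}).
\]
This length is smaller than any power of $g$, while $g\log\sigma\to0$.

\begin{lemma}\label{lem:static}
Assume \textup{(R)} and let $s=\sigma^5$. Let $\Phi$ be admissible for $\nu$, with excess energy $\cD$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $g^2\cP_s[\Phi]\le Cg\sE$.
\item If $\cD=o(\sE)$, then $16\pi g^2\cP_s[\Phi]=\gamma\nu\sE+o(g\sE)$. If in addition $Ng\to\infty$, then the law of $x_1\sqrt{\nu/N}$ under $|\Phi|^2$ converges weakly to $(32\pi)^{-1}(8-|y|^2)_+\dd y$.
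\item If $Ng\to\infty$ and $\langle\cI\rangle_\Phi=(2+o(1))\sE/\nu$, then
\[
\big|16\pi g^2\cP_s[\Phi]-\gamma\nu\sE\big|\le2g\cD+o(g\sE).
\]
\end{enumerate}
\end{lemma}

\noindent\textbf{Organisation of the paper.} Section~\ref{sec:main} contains the proofs of Theorems~\ref{th:shift} and~\ref{th:long}. Proposition~\ref{prop:pairs} and Lemmas~\ref{lem:moment} and~\ref{lem:static} are proved in Section~\ref{sec:pairs}. The estimate on clusters that makes Theorem~\ref{th:shift} uniform in $N$ is stated in Section~\ref{sec:main} and proved in Section~\ref{sec:clusters}.

\section{Proof of Theorems~\ref{th:shift} and~\ref{th:long}}\label{sec:main}

\subsection{The excess energy}

Put $I_\nu=\langle\cI\rangle_{\Psi^\nu}$ and $\cK_\nu=\cK[\Psi^\nu]$. By perturbation theory, $E(\nu)$ is an analytic and strictly concave function of $\nu^2$, with derivative $I_\nu/4$. Concavity allows us to differentiate \eqref{eq:input}, so that
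\begin{equation}\label{eq:Inu}
I_\nu=(2+o(1))\,\sE/\nu
\end{equation}
locally uniformly in $\nu$. The formula $F(I_\nu)=E(\nu)-\nu^2I_\nu/4$ defines a $C^1$ function $F$ with $F'(I_\nu)=-\nu^2/4$. The virial identity for the stationary state $\Psi^\nu$ reads
\begin{equation}\label{eq:static-virial}
8F(I_\nu)-2\nu^2I_\nu+4\cK_\nu=0,\qquad\text{that is,}\qquad \frac{\mathrm d}{\mathrm dI}\big(IF(I)\big)\Big|_{I=I_\nu}=-\frac{\cK_\nu}2 .
\end{equation}

By conservation of energy, $\Psi_t$ is admissible for $\omega$, uniformly in $t\in\R$. Hence \eqref{eq:coercive} gives $I(t)\le C\sE$ and $|\dot I(t)|\le4I(t)^{1/2}\|\nabla\Psi_t\|\le C\sE$. Taking $\nu$ large but fixed in the inequality $E(\nu)\le\langle H_\omega\rangle_{\Psi_t}+\nu^2I(t)/4$, we also find $I(t)\ge\sE/C$. There is therefore a unique $\nu(t)$ with $I_{\nu(t)}=I(t)$, and by \eqref{eq:Inu}
\begin{equation}\label{eq:nut}
\nu(t)=(1+o(1))/q(t),\qquad C^{-1}\le q(t)\le C,
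\end{equation}
uniformly in $t$. We remove the collective radial velocity by setting
\[
\Phi_t=\exp\Big(-\ii\frac{\varepsilon\dot I(t)}{8I(t)}|X|^2\Big)\Psi_t .
\]
This does not change $\cK$ or $\cB_s$. It does not change $p_{ij}^s$ either, because at fixed $Y$ the phase depends only on $|x|$. The state $\Phi_t$ is admissible for $\nu(t)$, with excess energy
\[
\cD(t)=\langle H_0\rangle_{\Psi_t}-\frac{\dot I(t)^2}{16I(t)}-F(I(t)),\qquad\cD(0)=0 .
\]
Write $\cK(t)=\cK[\Psi_t]$. Combining \eqref{eq:virial}, \eqref{eq:static-virial} and $\frac{\mathrm d}{\mathrm dt}\langle H_0\rangle_{\Psi_t}=-\omega^2\dot I/4$, we obtain the exact identity
\[
\frac{\mathrm d}{\mathrm dt}\big(I\cD\big)=-\frac12\dot I\,\big(\cK(t)-\cK_{\nu(t)}\big).
\]
Consequently,
\begin{equation}\label{eq:gronwall}
\cD(t)\le C\int_0^t|\cK(t')-\cK_{\nu(t')}|\dd t' .
\end{equation}

We may assume $T\ge1$. Let $t_*=T$ in the setting of Theorem~\ref{th:shift}, and $t_*=T/g$ in that of Theorem~\ref{th:long}. In the next three subsections we show that
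\begin{equation}\label{eq:goal}
\cK_\nu=\gamma\nu\sE+o(g\sE)\qquad\text{and}\qquad\int_0^{t_*}|\cK(t)-\gamma\nu(t)\sE|\dd t=o(g\sE t_*),
\end{equation}
the first estimate being locally uniform in $\nu$. We denote by $\fr(t)$ any nonnegative function whose integrals over intervals of length one are $o(g\sE)$, uniformly in the interval.

\subsection{Repulsive interactions and bounded times}

Assume (R). Let $d_i(X)$ be the distance from $x_i$ to its second nearest neighbour. This is the radius of the smallest closed disc centred at $x_i$ that contains three particles, so $d_i\le d_j+|x_i-x_j|$. Define
\[
G(\lambda)=\sum_{i=1}^N\int_{\{d_i<\lambda\}}\Big(|\nabla_i\Phi|^2+\sum_{j\ne i}v(x_i-x_j)|\Phi|^2\Big)\dd X .
\]
Let $\Xi_{ij}(Y)$ be equal to $1$ if $|x_k-y_{ij}|<\sigma^4/4$ for some $k\ne i,j$, and to $0$ otherwise. The next lemma is proved in Section~\ref{sec:clusters}.

\begin{lemma}[Clusters]\label{lem:clusters}
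Assume \textup{(R)} and let $s=\sigma^5$. If $\Phi$ is admissible with excess energy $\cD$, then
\begin{equation}\label{eq:clusters}
G(\sigma^4)+\cB_s[\Phi]\le C\cD+Cg^{5/2}N .
\end{equation}
Moreover, for every configuration $X$ and $N$ large,
\begin{equation}\label{eq:tails}
R^{-2}\sum_{i<j}(1-\Xi_{ij})(1-\chi_{ij}^s)\one_{\{|x_i-x_j|\le R\}}\le g^3N .
\end{equation}
\end{lemma}

Take $s=\sigma^5$, so that $r=\sigma^{200}$ and $\log(r/a)=(1+o(1))/(2g)$. Put
\[
k_{ij}(Y)=\int W(x)|(\Psi_t)_{ij}(x,Y)|^2\dd x .
\]
Recall that $g\sE$ is of order $g^2N$. Proposition~\ref{prop:pairs}, \eqref{eq:Wf} and Lemma~\ref{lem:static}(i) give
\begin{equation}\label{eq:isolated-part}
\Big|\sum_{i<j}\int\chi_{ij}^sk_{ij}\dd Y-16\pi g^2\cP_s[\Phi_t]\Big|\le\fr(t).
\end{equation}
Since $|W|\le CR^{-2}\one_{B_R}$, the rest of $\cK(t)$ is bounded by $C\cB_s[\Phi_t]$, and hence by $C\cD(t)+o(g\sE)$. We use Lemma~\ref{lem:static}(ii) when $\cD(t)\le g\sE$, and Lemma~\ref{lem:static}(i) otherwise. In both cases
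\begin{equation}\label{eq:linear}
|\cK(t)-\gamma\nu(t)\sE|\le C\cD(t)+\fr(t).
\end{equation}
The same argument applies to the stationary solution generated by $\Psi^\nu$, whose excess energy vanishes. This proves the first half of \eqref{eq:goal}. Now \eqref{eq:gronwall}, \eqref{eq:linear} and Gr\"onwall's lemma give $\cD=o(g\sE)$ on $[0,T]$. Inserting this in \eqref{eq:linear} proves the second half.

\subsection{Repulsive interactions and long times}

Under the hypotheses of Theorem~\ref{th:long} we can gain a factor $g$ in \eqref{eq:linear}. We use a second scale $s'=R^{1/80}$, for which $r'=R^{1/2}$, and the inequality
\[
1-\chi_{ij}^s\le(1-\Xi_{ij})(1-\chi^s_{ij})+(1-\chi_{ij}^{s'})+\Xi_{ij}\chi_{ij}^{s'} .
\]
We multiply it by $|k_{ij}|$, integrate over $Y$ and sum over the pairs. The first term contributes at most $Cg^3N$, by \eqref{eq:tails}. For the second we apply Lemma~\ref{lem:moment}, where now $\delta=1/2$. Since $R\le e^{-1/(3g)}$ and $N^4\le e^{1/(250g)}$, its contribution is at most
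\[
Cg^{-1}N^5e^{-1/(240g)}=o(g^2N).
\]
For the third term we use Proposition~\ref{prop:pairs} at scale $s'$, followed by \eqref{eq:scat} and $\log(r'/a)\ge1/(Cg)$. With $\Phi=\Phi_t$, this gives
\begin{align*}
\sum_{i<j}\int\Xi_{ij}\chi_{ij}^{s'}|k_{ij}|\dd Y
&\le\frac{4\pi}{\log^2(r'/a)}\sum_{i<j}\int\Xi_{ij}\chi_{ij}^{s'}p_{ij}^{s'}\dd Y+\fr(t)\\
&\le Cg\sum_{i<j}\int\Xi_{ij}\chi_{ij}^{s'}\int_{B_{r'}}\big(2|\nabla_x\Phi_{ij}|^2+v|\Phi_{ij}|^2\big)\dd x\dd Y+\fr(t).
\end{align*}
The pairs that contribute are $s'$-isolated, hence disjoint, and they satisfy $d_i,d_j<\sigma^4$. As $2|\nabla_x\Phi_{ij}|^2\le|\nabla_i\Phi|^2+|\nabla_j\Phi|^2$, the last sum is at most $G(\sigma^4)$. Together with \eqref{eq:clusters}, \eqref{eq:isolated-part} and Lemma~\ref{lem:static}(iii), we obtain
\begin{equation}\label{eq:linear-long}
|\cK(t)-\gamma\nu(t)\sE|\le Cg\cD(t)+\fr(t).
\end{equation}
Thus \eqref{eq:gronwall} and the first half of \eqref{eq:goal} give $\cD(t)\le Cg\int_0^t\cD+o(\sE)$ for $t\le T/g$, so that $\cD=o(\sE)$ on $[0,T/g]$. Inserting this in \eqref{eq:linear-long} proves \eqref{eq:goal}. By Lemma~\ref{lem:static}(ii) and \eqref{eq:nut}, it also proves \eqref{eq:profile}.

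\subsection{Attractive interactions}

Assume (A), so that $g\sE$ is of order one. We take $s=R^{1/40}$, and in the polynomial case we require $\beta>120/\delta$. The right-hand sides in Proposition~\ref{prop:pairs} and Lemma~\ref{lem:moment} then tend to zero. Fix a radial function $0\le U_1\in C_{\mathrm c}^\infty(B_1)$ with integral one, and put
\[
U_R=R^{-2}U_1(\cdot/R),\qquad\cQ(t)=\frac1{N(N-1)}\sum_{i<j}\langle U_R(x_i-x_j)\rangle_{\Psi_t}.
\]
We apply Proposition~\ref{prop:pairs} with $U=W$ and with $U=U_R$, bound the remaining pairs by Lemma~\ref{lem:moment}, and eliminate $\cP_s$. Since $\int U_Rf^2=1+o(1)$, we find
\begin{equation}\label{eq:KQ}
\Big|\cK(t)-\frac{\alpha^2+o(1)}{4\pi}\cQ(t)\Big|\le\fr(t).
\end{equation}
For small $\tau>0$, \eqref{eq:input} applies to the potentials $w\pm\tau U_1$. With $\Phi_t$ as a trial state, it gives
\begin{equation}\label{eq:FH}
\pm\tau\cQ(t)\ge\nu(t)\big(e(\alpha\pm\tau)-e(\alpha)\big)-\cD(t)/N-o(1).
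\end{equation}
In particular $\cQ(t)\le C$. The same estimates hold for $\Psi^\nu$, with $\cD=0$. Hence $|\cK(t)|\le C+\fr(t)$ and $|\cK_\nu|\le C$, and \eqref{eq:gronwall} shows that $\cD\le C$ on $[0,T]$. Letting $N\to\infty$ and then $\tau\to0$ in \eqref{eq:FH}, we get $\cQ(t)=\nu(t)e'(\alpha)+o(1)$ uniformly on $[0,T]$, and likewise for $\Psi^\nu$. As $\gamma\sE=\alpha^2e'(\alpha)/(4\pi)+o(1)$, the estimate \eqref{eq:KQ} implies \eqref{eq:goal}.

\subsection{Conclusion}

Conservation of energy and \eqref{eq:static-virial} with $\nu=1$ turn \eqref{eq:virial} into
\[
\ddot q+4\omega^2q=2(1+\omega^2)+\frac{4}{I_1}\big(\cK(t)-\cK_1\big).
\]
By \eqref{eq:Inu}, \eqref{eq:nut} and \eqref{eq:goal}, the function $q$ thus solves \eqref{eq:ode} up to an error that is $o(gt_*)$ in $L^1(0,t_*)$.

Equation \eqref{eq:ode} describes a motion in a convex potential well, so $q_*$ is periodic. On bounded intervals we have $q_*=q_0+\gamma q_1+O(\gamma^2)$ in $C^2$, where $q_1$ has vanishing initial data and
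\[
q_0=A+B\cos2\omega t,\quad A=\frac{\omega^2+1}{2\omega^2},\quad B=\frac{\omega^2-1}{2\omega^2},\quad\ddot q_1+4\omega^2q_1=2\Big(\frac1{q_0}-1\Big).
\]
In particular $q_*\ge1/C$. Duhamel's formula for the harmonic oscillator gives
\[
|q-q_*|(t)+|\dot q-\dot q_*|(t)\le Cg\int_0^t|q-q_*|\dd t'+o(gt_*),\qquad 0\le t\le t_* .
\]
Since $gt_*\le T$, it follows that $\|q-q_*\|_{C^1([0,t_*])}=o(gt_*)$.

It remains to compute the period of $q_*$. At $t_0=\pi/(2\omega)$ we have $\dot q_0(t_0)=0$, $\ddot q_0(t_0)=4\omega^2B\neq0$ and
\[
\dot q_1(t_0)=-\frac1\omega\int_0^\pi\frac{\cos\theta}{A+B\cos\theta}\dd\theta=\frac{2\pi\omega^2B}{(1+\omega)^2}.
\]
The first positive zero of $\dot q_*$, which is half of the period, is therefore
\[
\frac{\pi}{2\omega}-\frac{\pi\gamma}{2(1+\omega)^2}+O(\gamma^2)=\frac\pi\Omega+O(g^2).
\]
The zeros of $\dot q_*$ are the multiples of this number, and they are simple, uniformly in $N$. This proves Theorem~\ref{th:shift}. By periodicity we also have $q_*(t)=A+B\cos\Omega t+O(g+g^2t)$ for all $t\ge0$, which completes the proof of Theorem~\ref{th:long}. \qed

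\section{Isolated pairs and other results}\label{sec:pairs}

Proposition~\ref{prop:pairs} is a smoothing estimate in the sense of Kato \cite{Kat}. It rests on the following two-body bound, which is uniform in the spectral parameter.

\begin{lemma}\label{lem:twobody}
Let $R\le r\le1$ and $z\in\R$, and let $\psi\in H^2(\R^2)$ be supported in $B_1$. Then
\[
\sup_{|x|\le r}|\psi(x)-\psi(0)f(x)|\le C\Lambda^2r^{1/10}\big(\|(h-z)\psi\|_2+\|\psi\|_2\big).
\]
\end{lemma}

\begin{proof}
Put $S=(h-z)\psi$ and $k=|z|^{1/2}$. Note that $|f|\le C\Lambda$ on $B_1$.

Suppose first that $k\ge r^{-1/5}$. Let $\Gamma_z$ be the convolution kernel of $(-2\Delta-z-\ii0)^{-1}$. It equals $\frac\ii8H_0^{(1)}(k|x|/\sqrt2)$ for $z>0$ and $\frac1{4\pi}K_0(k|x|/\sqrt2)$ for $z<0$, and so
\[
|\Gamma_z(x)|\le C\min\big\{(k|x|)^{-1/2},\ \log(2+|x|^{-1})\big\}.
\]
Since $\psi$ and $S$ are supported in $B_1$, we have
\[
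\psi=\Gamma_z*S-\Gamma_z*(v\psi)\qquad\text{and}\qquad\|\Gamma_z*S\|_\infty\le Ck^{-1/2}\|S\|_2 .
\]
It suffices to show that $\|\psi\|_\infty\le C\Lambda k^{-1/2}\|S\|_2$. In case (A) this follows from $\|\Gamma_z*(v\psi)\|_\infty\le C\Lambda N^{-1}\|\psi\|_\infty$. In case (R) we have $\|\Gamma_z*(v\psi)\|_\infty\le C\Lambda\|v^{1/2}\psi\|_2$ and
\[
(1+M_z)v^{1/2}\psi=v^{1/2}(\Gamma_z*S),\qquad M_z\phi\coloneqq v^{1/2}\,\Gamma_z*(v^{1/2}\phi).
\]
So we only have to check that $(1+M_z)^{-1}$ is bounded uniformly in $z\in\R\setminus\{0\}$. By scaling we may take $R=1$ for this purpose. For $z<0$ we have $M_z\ge0$. For $z>0$ the operator $M_z$ is compact and norm continuous in $z$, and it tends to zero as $z\to\infty$. As $z\downarrow0$, its self-adjoint part is $M_{-z}+o(1)\ge-o(1)$, by the expansions of the Bessel functions at the origin. Finally, if $(1+M_z)\phi=0$ with $z>0$, then $u=\Gamma_z*(v^{1/2}\phi)$ is an outgoing solution of $(h-z)u=0$. It vanishes by Rellich's uniqueness theorem and unique continuation, and hence $\phi=-v^{1/2}u=0$. The uniform bound follows.

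Suppose now that $k\le r^{-1/5}$. Let $\Gamma=-(4\pi)^{-1}\log|x|$ and $u=\Gamma*(h\psi)$. By the Cauchy--Schwarz inequality,
\[
\mu\coloneqq\sup_{B_r}|u-u(0)|\le Cr^{1/2}\|h\psi\|_2\le Cr^{1/10}\big(\|S\|_2+\|\psi\|_2\big).
\]
The function $f+\Gamma*(vf)$ is radial and harmonic, hence constant. For any number $\xi$, the function $\phi=\psi-\xi f$ therefore satisfies
\begin{equation}\label{eq:zero-energy}
\phi+\Gamma*(v\phi)=u-u(0)+\mathrm{const}.
\end{equation}
In case (A) we take $\xi=\psi(0)$ and subtract from \eqref{eq:zero-energy} its value at the origin. This gives $\sup_{B_r}|\phi|\le\mu+C\Lambda N^{-1}\sup_{B_r}|\phi|$, which proves the claim.

In case (R) we choose $\xi$ such that $\int v\phi=0$, and take the scalar product of \eqref{eq:zero-energy} with $v\phi$. The constant drops out, and the logarithmic energy of a neutral charge is nonnegative. Hence $\|v^{1/2}\phi\|_2\le C\mu$. Going back to \eqref{eq:zero-energy}, we find $|\phi-\phi(0)|\le C\Lambda\mu$ on $B_r$. As $\int v\phi=0$, we also have $|\phi(0)|\le C\Lambda\mu$. The claim follows from $\psi-\psi(0)f=\phi-\phi(0)f$.
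\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pairs}]
We use the time $\tau=t/\varepsilon$. Since $\varepsilon\le1$, it is enough to prove the bound for the integral in $\tau$ over an interval $J$ of length one. Let $\varphi(\tau)$ be a translate of a fixed function in $C_{\mathrm c}^\infty(\R)$, with $\varphi=1$ on $J$.

The function $\Theta_{ij}=\eta(|x_i-x_j|/s)\,\eta(n_{ij}^s)$ is supported where the pair is $s$-isolated. There we have $n^s_{ij}\le1$. The first and second derivatives of $\zeta$ are bounded by $C\zeta$, so the Cauchy--Schwarz inequality gives, on this support,
\[
\big|[\Delta_X,\Theta_{ij}]\Phi\big|^2\le Cs^{-4}|\Phi|^2+Cs^{-2}\Big(|\nabla_i\Phi|^2+|\nabla_j\Phi|^2+\sum_{k\ne i,j}\zeta\Big(\frac{x_k-y_{ij}}{s}\Big)|\nabla_k\Phi|^2\Big).
\]
Isolated pairs are disjoint and their centres are $2s$ apart. For each $k$, the sum of $\zeta((x_k-y_{ij})/s)$ over the isolated pairs is thus bounded. As $\|\nabla\Phi\|^2\le CN$, we obtain
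\begin{equation}\label{eq:commutator}
\sum_{i<j}\Big(\|\Theta_{ij}\Phi\|^2+\big\|[\Delta_X,\Theta_{ij}]\Phi\big\|^2\Big)\le Cs^{-4}N,\qquad\sum_{i<j}\|\nabla_x(\Theta_{ij}\Phi)\|^2\le Cs^{-2}N .
\end{equation}

On the support of $\Theta_{ij}$, the particles $i$ and $j$ do not interact with the others. Hence $H_\nu$ acts there as $h+\varepsilon^2\nu^2|x|^2/8+H'$, where $h$ acts on $x$ and $H'$ is a self-adjoint Schr\"odinger operator in the variables $Y$. The function $u_{ij}=\varphi(\tau)e^{\ii\tau H'}\Theta_{ij}\Phi$ is supported in $|x|\le s$, and it satisfies $(\ii\partial_\tau-h)u_{ij}=S_{ij}$ with
\[
S_{ij}=e^{\ii\tau H'}\Big(\big(\ii\varphi'+\tfrac18\varphi\,\varepsilon^2\nu^2|x|^2\big)\Theta_{ij}\Phi+\varphi\,[\Delta_X,\Theta_{ij}]\Phi\Big).
\]
We take the Fourier transform in $\tau$, apply Lemma~\ref{lem:twobody} for each frequency and each $Y$, and use Plancherel's theorem. The unitary operator $e^{\ii\tau H'}$ commutes with evaluation at a point $x$. Since $r^{1/5}=s^8$, the first bound in \eqref{eq:commutator} gives, for every $x$ with $|x|\le r$,
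\begin{equation}\label{eq:shape}
\int_J\sum_{i<j}\int\chi^s_{ij}\,\big|\Phi_{ij}(x,Y)-\Phi_{ij}(0,Y)f(x)\big|^2\dd Y\dd\tau\le Cg^{-4}s^4N .
\end{equation}

Put $\xi_{ij}(Y)=\overline\Phi_{ij}(r,Y)/f(r)$, and recall that $f(r)\ge1/2$ and that $|f|\le C$ on $B_R$. Averaging \eqref{eq:shape} over $|x|=r$, we see that for $|x|\le R$ it remains true with $\xi_{ij}(Y)$ in place of $\Phi_{ij}(0,Y)$. Every $\psi$ supported in $B_1$ satisfies $2\pi|\overline\psi(r)|^2\le|\log r|\,\|\nabla\psi\|_2^2$. The second bound in \eqref{eq:commutator} therefore yields
\[
\sum_{i<j}\int\chi_{ij}^s|\xi_{ij}|^2\dd Y\le Cg^{-1}s^{-2}N .
\]
The expression inside the absolute value in the statement is $\int U(|\Phi_{ij}|^2-|\xi_{ij}f|^2)\dd x$. By the Cauchy--Schwarz inequality and $\|U\|_1\le C$, the left-hand side of the statement is at most $C(g^{-4}s^4+g^{-5/2}s)N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
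Put $\nu=\omega$ when $\Phi=\Psi_t$. We claim that $\|H_\nu\Phi\|\le CN$. This is clear for ground states. The eigenvalue equation for $\Psi^1$ and \eqref{eq:coercive} give
\[
\sE\langle\cI\rangle_{\Psi^1}=\langle\cI^{1/2}\Psi^1,H_1\cI^{1/2}\Psi^1\rangle-\varepsilon^2\ge\frac{c_0}4\|\cI\Psi^1\|^2-1 .
\]
Hence $\|\cI\Psi^1\|\le CN$, and $\|H_\omega\Psi_t\|=\|H_\omega\Psi^1\|\le CN$.

Let $\varrho=(\frac12|x_1-x_2|^2+\frac23|x_3-y_{12}|^2)^{1/2}$ be the distance to the subspace $\{x_1=x_2=x_3\}$. This subspace has codimension four, so Hardy's inequality reads $\varrho^{-2}\le-\Delta_X$. For $\Theta=(\varrho+\tau)^{-\delta}$ with $\tau>0$, we obtain
\begin{align*}
c_0\|\nabla(\Theta\Phi)\|^2\le\langle\Theta\Phi,H_\nu\Theta\Phi\rangle&=\operatorname{Re}\langle\Theta^2\Phi,H_\nu\Phi\rangle+\|\Phi\nabla\Theta\|^2\\
&\le CN\|\Theta^2\Phi\|+\delta^2\|\nabla(\Theta\Phi)\|^2 .
\end{align*}
Here $\delta^2=c_0/4$, and $\|\Theta^2\Phi\|\le1+\|\Phi/\varrho\|\le C\sqrt N$ because $\delta\le1/2$. Thus $\|\Theta\Phi\|_{H^1}^2\le CN^{3/2}$. We use the two-dimensional inequality $R^{-2}\one_{B_R}\le C\Lambda(1-\Delta)$ and let $\tau\to0$, which gives
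\[
R^{-2}\big\langle\varrho^{-2\delta}\one_{\{|x_1-x_2|\le R\}}\big\rangle_\Phi\le Cg^{-1}N^{3/2}.
\]
Now $1-\chi_{12}^s\le2n_{12}^s$, and $\zeta((x_3-y_{12})/s)\le C(s/\varrho)^{2\delta}$ whenever $|x_1-x_2|\le s$. The lemma follows by summing over at most $N^3$ triples.
\end{proof}

The next inequality is used in the proofs of both Lemma~\ref{lem:static} and Lemma~\ref{lem:clusters}. As in Dyson's lemma \cite{Dys}, we move one particle while the others are frozen.

\begin{lemma}\label{lem:hardy}
Assume \textup{(R)}. For every $\Phi\in H^1(\R^{2N})$ and $0<\lambda\le1$,
\[
\sum_{j=1}^N\big\langle(d_j+R)^{-2}\one_{\{d_j<\lambda\}}\big\rangle_\Phi\le Cg^{-1}G(2\lambda).
\]
\end{lemma}

\begin{proof}
Fix $b\in(0,1)$ such that $v\ge C^{-1}R^{-2}$ on $B_{bR}$. For $0<d\le1$ we have
\begin{equation}\label{eq:neumann}
(d+R)^{-2}\int_{B_d}|\psi|^2\le Cg^{-1}\int_{B_d}\big(|\nabla\psi|^2+v|\psi|^2\big).
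\end{equation}
This is clear for $d\le bR$. For $d>bR$ it follows from the Poincar\'e inequality, since the means of $\psi$ over $B_d$ and over $B_{bR}$ differ by at most $C\Lambda^{1/2}\|\nabla\psi\|_{L^2(B_d)}$.

Fix $i\ne j$, freeze all the particles except $i$, and put $d=\min_{k\ne i,j}|x_k-x_j|$. The condition $|x_i-x_j|<d$ says that $i$ is the nearest neighbour of $j$. In that case $d_j=d$ and $d_i\le2d$. When $d<\lambda$ we apply \eqref{eq:neumann} in the variable $x_i-x_j$. We then integrate over the other variables and sum over $i$ and $j$. This proves the lemma, because a point of the plane is the nearest neighbour of at most six others.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:static}]
It is enough to prove the claims along a subsequence of any given sequence of admissible states. We may thus assume that $\nu$ converges, that $1/(Ng)\to\hslash^2\in[0,\infty)$, and that the law of $x_1/\sqrt N$ converges weakly to a probability measure $\rho$. These laws are tight, since their second moments are $\langle\cI\rangle_\Phi/(gN)\le C$. We keep the name $\nu$ for the limit and define
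\[
\cF_\nu[\rho]=\hslash^2\int|\nabla\sqrt\rho|^2+\frac{\nu^2}4\int|y|^2\rho+4\pi\int\rho^2,
\]
where the first term is omitted if $\hslash=0$. Up to a dilation, this is the functional in \eqref{eq:nls} or its Thomas--Fermi limit. It has a unique minimiser $\rho_\nu=\nu\rho_1(\sqrt\nu\,\cdot)$, and $\rho_1=(32\pi)^{-1}(8-|y|^2)_+$ if $\hslash=0$. By \eqref{eq:input}, \eqref{eq:gamma} and the convergence of the NLS minimisers \cite[Section 2]{LSY},
\begin{equation}\label{eq:limits}
\frac{E(\nu)}{gN}\longrightarrow\cF_\nu[\rho_\nu]\qquad\text{and}\qquad\frac{\gamma\nu\sE}{g^2N}\longrightarrow8\pi\int\rho_\nu^2 .
\end{equation}

As in \cite{LS}, we separate the kinetic energy near collisions from the rest. Let $A_i$ be the set where $|x_i-x_j|<r$ for some $j\ne i$, and put $\mathcal T=\sum_i\int_{A_i^c}|\nabla_i\Phi|^2$. Since isolated pairs are disjoint, \eqref{eq:scat} gives
\begin{equation}\label{eq:split}
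\langle H_0\rangle_\Phi\ge\mathcal T+\frac{4\pi}{\log(r/a)}\cP_s=\mathcal T+(1+o(1))\,8\pi g\cP_s .
\end{equation}
This proves (i). We show below that
\begin{equation}\label{eq:liminf}
\liminf\frac{\cP_s}{N}\ge\frac12\int\rho^2\qquad\text{and}\qquad\liminf\frac{\mathcal T}{gN}\ge\hslash^2\int|\nabla\sqrt\rho|^2 .
\end{equation}
Together with \eqref{eq:split} and the lower semicontinuity of the second moment, this gives $\liminf\langle H_\nu\rangle_\Phi/(gN)\ge\cF_\nu[\rho]$. If $\cD=o(\sE)$, then $\rho=\rho_\nu$ and each of the three terms must converge to its lower bound. Hence $\cP_s/N\to\frac12\int\rho_\nu^2$, and (ii) follows from \eqref{eq:limits}.

In the setting of (iii) we have $\hslash=0$ and $\nu^2\langle\cI\rangle_\Phi/4=\nu\sE/2+o(\sE)$. The first bound in \eqref{eq:liminf} gives $8\pi g\cP_s+\nu^2\langle\cI\rangle_\Phi/4\ge E(\nu)-o(\sE)$. Combining it with \eqref{eq:split}, we find
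\[
\nu\sE/2-o(\sE)\le8\pi g\cP_s\le\nu\sE/2+\cD+o(\sE).
\]
As $\gamma=(1+o(1))g$, this proves (iii).

\smallskip
\emph{The first bound in \eqref{eq:liminf}.} Fix $\ell\ge1$, $\tau\in(0,1)$ and an integer $M$ much larger than $\ell^2$. Tile the plane with squares $Q$ of side $\ell$, and let $n_Q$ be the number of particles in $Q$. We call $Q$ \emph{good} if
\[
n_Q\le M\qquad\text{and}\qquad\tilde n_Q\coloneqq\sum_{k}e^{-\operatorname{dist}(x_k,Q)}\le M^2 .
\]
If $n_Q>M$, we divide $Q$ into $\lfloor\sqrt M/2\rfloor^2$ equal squares and see that at least half of its particles have $d_j<C\ell/\sqrt M$. By Lemma~\ref{lem:hardy} and $G\le2\langle H_0\rangle_\Phi\le CgN$, the expected number of particles in such squares is at most $C\ell^2N/M$. Moreover $\sum_Q\tilde n_Q\le CN$, so at most $CN/M^2$ squares have $\tilde n_Q>M^2$. Altogether, the expected number of particles outside the good squares is at most $C\ell^2N/M$.

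Fix a square $Q$ and the set $S$ of the labels of the $n$ particles that lie in it, and freeze the other particles. These data determine whether $Q$ is good, and we assume that it is. For a function $\phi$ on $Q^n$, define
\[
\mathfrak q(\phi)=\sum_{i<j\text{ in }S}\int_{D_{ij}}|\overline\phi_{ij}(r,Y)|^2\dd Y,
\]
where $D_{ij}$ is the set on which $y_{ij}\in Q$ is at distance at least $\sqrt s$ from $\partial Q$ and from the other particles of $S$. On this set $n_{ij}^s\le e^{4-1/\sqrt s}M^2\le1/2$, so $\chi_{ij}^s=1$. Hence these configurations contribute at least $\mathfrak q(\Phi)$ to $\cP_s$.

For constant $\phi$ we have $\mathfrak q(\phi)=(1+o(1))\binom n2\ell^{-2}\|\phi\|^2$. For general $\phi$, we extend to $\R^{2n}$ and use $|\overline\psi(r)|^2\le C|\log r|\,\|\psi\|^2_{H^1(\R^2)}$, which gives $\mathfrak q(\phi)\le C_{M,\ell}|\log r|\,\|\phi\|_{H^1(Q^n)}^2$. We split $\Phi$ into its mean over $Q^n$ and a remainder, and apply the Poincar\'e inequality to the remainder. This yields
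\[
\mathfrak q(\Phi)\ge(1-\tau)\frac{n(n-1)}{2\ell^2}\|\Phi\|^2_{L^2(Q^n)}-C_{\tau,M,\ell}|\log r|\sum_{i\in S}\|\nabla_i\Phi\|^2_{L^2(Q^n)} .
\]
We integrate over the frozen particles and sum over $S$ and $Q$. The last terms add up to at most $C_{\tau,M,\ell}\,g^{-3/4}\|\nabla\Phi\|^2=o(N)$. Thus
\[
\cP_s\ge(1-\tau)\Big\langle\sum_{Q\text{ good}}\frac{n_Q(n_Q-1)}{2\ell^2}\Big\rangle_\Phi-o(N).
\]
Let $0\le\varphi\in C_{\mathrm c}(\R^2)$, and let $\varphi_Q$ be the value of $\varphi(\cdot/\sqrt N)$ at the centre of $Q$. Using $n_Q^2/(2\ell^2)\ge n_Q\varphi_Q-\ell^2\varphi_Q^2/2$, we obtain
\[
\liminf\frac{\cP_s}N\ge(1-\tau)\Big(\int\varphi\dd\rho-\frac12\int\varphi^2-\frac1{2\ell^2}-C\|\varphi\|_\infty\frac{\ell^2}M\Big).
\]
We let $M\to\infty$, then $\ell\to\infty$ and $\tau\to0$, and take the supremum over $\varphi$. This shows that $\rho\in L^2$ and proves the bound.

\smallskip
\emph{The second bound in \eqref{eq:liminf}.} We may assume that $\hslash>0$, so that $N\|\nabla_1\Phi\|^2\le CNg\le C$. For fixed $x_2,\dots,x_N$, the set $A_1$ has area at most $\pi Nr^2$. The H\"older and Gagliardo--Nirenberg inequalities give $\|\one_{A_1}\Phi\|^2\le Cr\sqrt N\|\nabla_1\Phi\|\to0$. For $Z\in C_{\mathrm c}^\infty(\R^2;\R^2)$ put $Z_N=N^{-1/2}Z(x_1/\sqrt N)$. We integrate the inequality
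\[
N|\nabla_1\Phi|^2\ge NZ_N\cdot\nabla_1|\Phi|^2-N|Z_N|^2|\Phi|^2
\]
over $A_1^c$. The integral of the right-hand side over $A_1$ tends to zero, by the Cauchy--Schwarz inequality. Hence $\liminf\mathcal T\ge\int(-\operatorname{div}Z-|Z|^2)\rho$, and the supremum over $Z$ is $\int|\nabla\sqrt\rho|^2$.
\end{proof}

\section{Proof of the cluster estimate: Lemma~\ref{lem:clusters}}\label{sec:clusters}

The error in \eqref{eq:clusters} is much smaller than the error in \eqref{eq:input}. We therefore compare directly with the exact ground state energy, by removing from $\Phi$ all the particles that belong to clusters.

\begin{proof}[Proof of Lemma~\ref{lem:clusters}]
\emph{The cost of a particle.} Let $E_n$ be the ground state energy of $n$ particles with the same trap and the same potential $v$, with $E_0=0$. We claim that
\begin{equation}\label{eq:chemical}
E_{n+1}\le E_n+C,\qquad0\le n<N .
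\end{equation}
Let $\Psi^{(n)}$ be the $n$-particle ground state. We use the trial function $\Psi^{(n)}(x_1,\dots,x_n)\,\varphi$, which need not be symmetric, where
\[
\varphi(x,x_1,\dots,x_n)=\min\Big\{1,\ \big(3\sqrt N+1-|x|\big)_+,\ \big(\min_{k\le n}|x-x_k|-1\big)_+\Big\}.
\]
The function $\varphi$ has a bounded gradient in all the variables and is supported in $|x|\le4\sqrt N$. It satisfies $\int\varphi^2\dd x\ge9\pi N-4\pi n\ge5\pi N$. On its support the new particle does not interact with the others, and its trapping potential is bounded. By the eigenvalue equation for $\Psi^{(n)}$,
\[
E_{n+1}-E_n\le\frac{\int|\Psi^{(n)}|^2\big(|\nabla\varphi|^2+\varepsilon^2\nu^2|x|^2\varphi^2/4\big)}{\int|\Psi^{(n)}|^2\varphi^2}\le C .
\]

\smallskip
\emph{Removing the clusters.} Let $k\in\{1,2,3\}$. Define $\theta_i(X)$ to be $\pi/2$ if $d_i\le\sigma^{k+1}$, to be $0$ if $d_i\ge\sigma^k/2$, and to be affine in $\log d_i$ in between. Since $|\nabla_Xd_i|^2\le2$, $|\log\sigma|=g^{-3/4}$ and $R\le\sigma^4$, we have
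\begin{equation}\label{eq:theta}
|\nabla_X\theta_i|^2+\sin^2\theta_i\le Cg^{3/2}(d_i+R)^{-2}\one_{\{d_i<\sigma^k/2\}} .
\end{equation}
For $S\subset\{1,\dots,N\}$ put $\Theta_S=\prod_{i\in S}\sin\theta_i\prod_{i\notin S}\cos\theta_i$. These functions are the components of the tensor product of the unit vectors $(\cos\theta_i,\sin\theta_i)$. Hence
\[
\sum_S\Theta_S^2=1,\qquad\sum_{S\ni i}\Theta_S^2=\sin^2\theta_i,\qquad\sum_S|\nabla\Theta_S|^2=\sum_i|\nabla\theta_i|^2 .
\]
By \eqref{eq:chemical}, the Hamiltonian of the particles outside $S$ is at least $E(\nu)-C|S|$. As $v\ge0$, it follows that
\[
H_\nu\ge E(\nu)-C|S|+\sum_{i\in S}\Big(-\Delta_{x_i}+\frac12\sum_{j\ne i}v(x_i-x_j)\Big).
\]
The IMS localisation formula then gives
\[
\sum_S\sum_{i\in S}\int\Big(|\nabla_i(\Theta_S\Phi)|^2+\frac12\sum_{j\ne i}v(x_i-x_j)|\Theta_S\Phi|^2\Big)\le\cD+\sum_i\big\langle|\nabla\theta_i|^2+C\sin^2\theta_i\big\rangle_\Phi .
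\]
We now use $\Theta_S^2|\nabla_i\Phi|^2\le2|\nabla_i(\Theta_S\Phi)|^2+2|\nabla_i\Theta_S|^2|\Phi|^2$, the bound \eqref{eq:theta} and Lemma~\ref{lem:hardy}. The result is
\[
G(\sigma^{k+1})\le2\cD+Cg^{1/2}G(\sigma^k).
\]
Starting from $G(\sigma)\le CgN$ and applying this three times, we get $G(\sigma^4)\le C\cD+Cg^{5/2}N$.

\smallskip
\emph{The tails of the cut-off.} Consider the pairs with $|x_i-x_j|\le R$ and $\Xi_{ij}=0$. Their centres are at least $s$ apart, and every particle $k\ne i,j$ satisfies $|x_k-y_{ij}|/s\ge1/(4\sigma)$. Summing first over the pairs and then over $k$, we see that the sum of $n_{ij}^s$ over these pairs is at most $CNe^{-1/(8\sigma)}$. Since $1-\chi^s_{ij}\le2n^s_{ij}$ and $R^{-2}\le e^{1/g}$, this proves \eqref{eq:tails}.

\smallskip
\emph{Counting the close pairs.} To bound $\cB_s$, it remains to show that
\begin{equation}\label{eq:count}
R^{-2}\sum_{i<j}\big\langle\Xi_{ij}\one_{\{|x_i-x_j|\le R\}}\big\rangle_\Phi\le CG(\sigma^4).
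\end{equation}
Let $S(X)$ be the set of particles $i$ that satisfy $d_i<\sigma^4/2$ and have a neighbour within distance $R$. Both members of every pair counted in \eqref{eq:count} belong to $S(X)$. Tile the plane with squares $Q$ of diameter $bR$, with $b$ as in the proof of Lemma~\ref{lem:hardy}, and let $n_Q$ be the number of particles of $S(X)$ in $Q$. The number of pairs is at most
\[
C\sum_Qn_Q^2=C|S(X)|+C\sum_Qn_Q(n_Q-1)\le C|S(X)|+CR^2\sum_{i\in S(X)}\sum_{j\ne i}v(x_i-x_j).
\]
The last term contributes at most $CG(\sigma^4)$ to \eqref{eq:count}.

For the term $|S(X)|$, we freeze all the particles except $i$. Suppose that $Q$ contains a position $x_i$ for which $i\in S(X)$, and let $\widetilde Q$ be the concentric disc of radius $3R$. Then $\widetilde Q$ contains $x_j+B_{bR}$ for some $j\neq i$, and $d_i<\sigma^4$ for all $x_i\in\widetilde Q$. By the Poincar\'e inequality,
\[
R^{-2}\int_Q|\Phi|^2\dd x_i\le C\int_{\widetilde Q}\Big(|\nabla_i\Phi|^2+\sum_{j\ne i}v(x_i-x_j)|\Phi|^2\Big)\dd x_i .
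\]
The discs $\widetilde Q$ have bounded overlap. Summing over $Q$ and $i$ and integrating over the frozen particles, we obtain $R^{-2}\langle|S(X)|\rangle_\Phi\le CG(\sigma^4)$. This proves \eqref{eq:count}, and with it the lemma.
\end{proof}

\end{document}
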